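\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}

\renewcommand\labelenumi{(\roman{enumi})}
\newtheorem{thmIntro}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{que}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\dist}{dist}

\title{Strong property (T) does not pass to lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct a locally compact group that has Lafforgue's strong property (T) and contains a lattice without it. This answers a question of de la Salle. The lattice even has a uniformly Lipschitz affine action on a Hilbert space with no fixed point. We deduce that strong property (T) is not a measure equivalence invariant of finitely generated groups. On the way, we prove strong property (T) for certain extensions by $\SL_3$ of groups of locally constant maps on the projective plane over a local field.
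\end{abstract}

\section{Introduction}

This article is about the behaviour of \emph{strong property (T)} under passing to lattices. Lafforgue \cite{Laf} introduced this property as a version of Kazhdan's property (T) in which unitary representations are replaced by representations whose norms may grow at a small exponential rate. A basic feature of property (T), and Kazhdan's reason for introducing it, is that it passes from a locally compact group to each of its lattices \cite[Theorem 1.7.1]{BHV}. We show that strong property (T) does not.

In \S\ref{intro:question} we recall the problem and what is known about it. In \S\ref{intro:main} we state the main result, and in \S\ref{intro:maps} we describe the groups that appear in its proof.

\subsection{Strong property (T) and lattices}\label{intro:question}

Let $G$ be a locally compact group with a compact symmetric generating set, and let $|\cdot|$ be the word length. An \emph{$(s,c)$-representation} is a strongly continuous representation $\pi$ of $G$ on a complex Hilbert space such that $\|\pi(g)\|\le e^{s|g|+c}$ for all $g$. Let $\mathcal C_{s,c}(G)$ be the completion of $C_c(G)$ for the norm $\sup_\pi\|\pi(\cdot)\|$, where $\pi$ runs over the $(s,c)$-representations.

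\begin{definition}
The group $G$ has \emph{strong property (T)} if there is $s>0$ such that, for every $c\ge0$, the algebra $\mathcal C_{s,c}(G)$ contains a \emph{Kazhdan projection}: an idempotent acting in every $(s,c)$-representation as a projection onto the invariant vectors.
\end{definition}

Lafforgue proved this property for $\SL_3$ over a local field, and showed that it passes to \emph{cocompact} lattices \cite{Laf}. The remaining simple groups of higher rank were treated by Liao \cite{Liao} and by de Laat and de la Salle \cite{dLdlS}. The latter point out that strong property (T) is not known to pass to other lattices \cite[\S7]{dLdlS}.

De la Salle then proved that all lattices in higher rank groups have strong property (T) \cite{dlS1}. He introduced a stronger property, proved it for higher rank groups, and showed that it passes to undistorted lattices. In the introduction of \cite{dlS1} he leaves open whether strong property (T) itself passes to lattices.

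\subsection{The counterexample}\label{intro:main}

Throughout, $F=\F_2(\!(\varpi)\!)$ and $H=\SL_3(F)$. The subgroup $\SL_3(\F_2[\varpi^{-1}])$ is a lattice in $H$ \cite{Har}.

\begin{thmIntro}[See Proposition \ref{prop:lattice} and Theorem \ref{thm:G}]\label{thm:main}
There is a countable discrete group $N$, on which $H$ acts by automorphisms with open stabilisers, such that the following hold.
\begin{enumerate}
\item The locally compact group $G=N\rtimes H$ has strong property (T).
\item The lattice $\Gamma=N\rtimes\SL_3(\F_2[\varpi^{-1}])$ acts on a Hilbert space by $6$-Lipschitz affine maps without a fixed point. In particular, $\Gamma$ does not have strong property (T).
\end{enumerate}
\end{thmIntro}

The group $H$ also has a cocompact lattice $\Delta$ \cite{BH}. Then $N\rtimes\Delta$ is a cocompact lattice in $G$, so it has strong property (T). Two lattices in the same group are measure equivalent, and we obtain the following.

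\begin{corollary}
Strong property (T) is not a measure equivalence invariant of finitely generated groups. Neither is the fixed point property for uniformly Lipschitz affine actions on Hilbert spaces.
\end{corollary}

This contrasts with Furman's theorem that property (T) is a measure equivalence invariant \cite{Fur}. For Banach fixed point properties there are positive results under integrability assumptions, due to Bader, Furman, Gelander and Monod for lattices \cite[Proposition 8.8]{BFGM}, and to Marrakchi and de la Salle for couplings \cite{MdlS}.

\subsection{Groups of locally constant maps}\label{intro:maps}

Let $I_m=\F_2^m$ and $I=\bigcup_m I_m$. We write $i\cdot j\in\{0,1\}$ for the standard bilinear form on $I$.

\begin{definition}
An involution $z$ in a finitely generated group $Q$ is a \emph{Heisenberg involution} if there are homomorphisms $x,y\colon I\to Q$, with images centralising $z$, such that $[x(i),y(j)]=z^{i\cdot j}$ and such that $x(i)$ and $y(i)$ have length $O(m)$ for $i\in I_m$.
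\end{definition}

Let $Z=\mathbb P^2(F)$, and let $C(Z,Q)$ be the discrete group of locally constant maps $Z\to Q$.

\begin{thmIntro}[See Theorem \ref{thm:L}]\label{thm:maps}
Let $Q$ be a finitely generated perfect group which is generated by Heisenberg involutions. Then $L=C(Z,Q)\rtimes H$ has strong property (T).
\end{thmIntro}

The group of Theorem \ref{thm:main} has the form $G=M\rtimes L$. Here $Q$ has a uniformly bounded representation on a Hilbert space $\cH$, and $M$ is a group of homogeneous functions $F^3\setminus\{0\}\to\cH$ that decay quickly at infinity. As in the construction of Eisenstein series, these functions are square summable over the integer points. This gives the affine action of $\Gamma$.

To produce $G$-invariant vectors, we start from an $L$-invariant vector and average its translates along a large orthonormal family of $\cH$. The representation of $Q$ is designed so that the limit does not change when the family is rescaled, and this makes the limit $L$-invariant. A suitable small translate of an orthonormal family is again orthonormal, so small elements of $M$ barely move the limit. Finally, the fast decay allows us to write a generator of $M$ as a sum of comparatively few conjugates of a very small element.

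\section{Averaging in representations of small exponential growth}

\subsection{Negligible sequences}

We write $\E$ for an average with respect to a uniform or Haar probability measure. If $X$ is a compact subgroup, we put $\pi(X)=\E_{x\in X}\pi(x)$.

Group elements depending on an integer $m\geq1$, and possibly on other parameters, are called \emph{short} if their length is $O(m)$, uniformly in these parameters. Now let $T_m$ be operators that are defined in every $(s,c)$-representation with $s$ small, and which may also depend on parameters. We say that $T_m$ \emph{decays at rate} $\gamma>0$ if for every $\gamma'<\gamma$ there is $s>0$ such that
\[\sup e^{\gamma' m}\|T_m\|<\infty\qquad\text{for every }c\geq0.\]
The supremum is over $m$, over the parameters and over all $(s,c)$-representations. We write $T_m\approx T'_m$ if $T_m-T_m'$ decays at some positive rate. The following facts will be used freely. None of them changes the rate.
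\begin{itemize}
\item The relation $\approx$ is preserved by averaging over parameters, by multiplication by $\pi(g)$ with $g$ short, and by multiplication by the Kazhdan projection of a subgroup with strong property (T).
\item If $\pi(g)T_m\approx T_m$ uniformly for $g$ in a compact set $S$, then the same holds for products of $O(m)$ elements of $S$, by telescoping.
\item If $T_{m+1}\approx T_m$, then $T_m$ has a limit $T$ for $s$ small, and $T_m\approx T$.
\end{itemize}
We shall decrease $s$ only finitely many times, and never in a way that depends on $c$.

Suppose that $P\in\mathcal C_{s,c}(G)$ is a limit of probability densities, and that $\pi(g)P=P$ for all $g$ and $\pi$. Then $P$ fixes every invariant vector, so it is a Kazhdan projection. The class of $(s,c)$-representations is stable under passing to the contragredient $g\mapsto\pi(g^{-1})^*$, so the algebra has an involution. We have $P^*P=P$, hence $P$ is real and self-adjoint, as is required in \cite{Laf}. In particular $P\pi(g)=P$.

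The next criterion is a form of de la Salle's local characterisation of Kazhdan projections \cite{dlS2}.

\begin{lemma}\label{lem:criterion}
Let $\mu_m\in C_c(G)$ be probability densities supported on short elements. Assume that $\pi(g)\pi(\mu_m)\approx\pi(\mu_m)$, uniformly for $g$ in a compact generating set. Then for $s$ small and every $c$, the sequence $\mu_m$ converges to a Kazhdan projection.
\end{lemma}

\begin{proof}
For probability measures $\nu$ supported on short elements we have $\pi(\nu)\pi(\mu_m)\approx\pi(\mu_m)$. Let $\check\mu_m$ be the image of the measure $\mu_m$ under inversion. Passing to the contragredient and taking adjoints gives $\pi(\check\mu_m)\pi(\nu)\approx\pi(\check\mu_m)$. Hence, for $n\in\{m,m+1\}$,
\[\pi(\mu_n)\approx\pi(\check\mu_m)\pi(\mu_n)\approx\pi(\check\mu_m).\]
So $\mu_m$ converges, and its limit $P$ satisfies $\pi(g)P=P$.
\end{proof}

\subsection{Two Fourier estimates}

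Estimates of the following kind are at the heart of Lafforgue's method \cite{Laf}. Averages over subgroups of Heisenberg groups are used in a similar way by Oppenheim \cite{Opp}.

\begin{lemma}\label{lem:walsh}
For vectors $(\xi_j)_{j\in I_m}$ in a Hilbert space,
\[\E_{i\in I_m}\big\|\E_{j\in I_m}(-1)^{i\cdot j}\xi_j\big\|\le2^{-m/2}\max_j\|\xi_j\|.\]
\end{lemma}

\begin{proof}
This follows from Parseval's identity and the Cauchy--Schwarz inequality.
\end{proof}

\begin{lemma}\label{lem:heis}
Let $X,Y,C$ be closed subgroups of a compact group, with $C$ central and $[X,Y]\subseteq C$, and let $z\in C$. Assume that for every character $\chi$ of $C$ with $\chi(z)\ne1$, the subgroup $X_\chi=\{x\in X\mid\chi([x,Y])=1\}$ has index at least $n$ in $X$. If $\pi$ is a representation of the compact group on a Hilbert space, with norms at most $b$, then
\[\|(1-\pi(z))\pi(X)\pi(Y)\|\le2b^2n^{-1/2}.\]
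\end{lemma}

\begin{proof}
Averaging the inner product changes operator norms by a factor at most $b^2$. So we may assume that $\pi$ is unitary, and then that $C$ acts by a character $\chi$ with $\chi(z)\neq1$. For $x\in X\setminus X_\chi$, the operator $\pi(x)$ sends $Y$-invariant vectors to eigenvectors for a non-trivial character of $Y$. Thus $\pi(Y)\pi(x)\pi(Y)=0$, and
\[\|\pi(X)\pi(Y)\|^2=\|\pi(Y)\pi(X)\pi(Y)\|\le 1/n.\qedhere\]
\end{proof}

\subsection{Mixing in \texorpdfstring{$\SL_3$}{SL3}}

Let $\cO=\F_2[\![\varpi]\!]$ and $K=\SL_3(\cO)$. Let $K_1$ be the kernel of $K\to\SL_3(\F_2)$, and put
\[a=\mathrm{diag}(\varpi^{-2},\varpi,\varpi).\]
The set $K\cup\{a^{\pm1}\}$ generates $H$. We use Lafforgue's theorem in the following form.

\begin{theorem}[{\cite[\S3]{Laf}, see also \cite[\S3]{dlS1}}]\label{thm:lafforgue}
The group $H$ has strong property (T), and its Kazhdan projection $P_H$ satisfies $\pi(K)\pi(a^m)\pi(K)\approx P_H$.
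\end{theorem}

We need to replace $K$ by $K_1$ on both sides. The result is a quantitative statement of Howe--Moore type.

\begin{proposition}\label{prop:mixing}
We have $\pi(K_1)\pi(a^{m})\pi(K_1)\approx P_H$ and $\pi(K_1)\pi(a^{-m})\pi(K_1)\approx P_H$.
\end{proposition}

\begin{proof}
The second statement follows from the first by passing to the contragredient. Denote the elementary matrices by $x_{ij}(t)$, and put $N^-(\mathfrak a)=x_{21}(\mathfrak a)x_{31}(\mathfrak a)$ for an ideal $\mathfrak a\subseteq\cO$. Let $B$ be the stabiliser in $K$ of the line through $(1,0,0)$. Let $J=K_1B$, and let $J'$ be the transpose of $J$.

We first show that for $K'\in\{K,J'\}$,
\begin{equation}\label{eq:shrink}
\pi(K)\pi(a^m)\pi(K')\approx P_H\quad\Longrightarrow\quad\pi(J)\pi(a^m)\pi(K')\approx P_H.
\end{equation}
Put
\[S_m=\pi(K)\pi(a^m)\pi(K'),\qquad D_m=\pi(N^-(\varpi^3\cO))\pi(a^m)\pi(K').\]
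The matrices in $K$ whose upper left entry is a unit form the set $N^-(\cO)B$, which has measure $4/7$. Let $\nu$ be the uniform probability measure on its complement in $K$. It is right $K_1$-invariant. Since $a^{-m}Ba^m\subseteq K'$ and $a^{-1}N^-(\varpi^3\cO)a=N^-(\cO)$, we have
\[S_m=\tfrac47\pi(a^{-1})D_{m+1}+\tfrac37\pi(\nu)D_m.\]
Therefore
\[D_{m+1}-P_H=\tfrac74\pi(a)(S_m-P_H)-\tfrac34\pi(a)\pi(\nu)(D_m-P_H).\]
Each power $(\pi(a)\pi(\nu))^j$ is an average over elements of length at most $2j$. So iterating this identity gives
\[\|D_{m+1}-P_H\|\le e^{2sm+c}\Big(\tfrac74\sum_{j<m}(\tfrac34)^j\|S_{m-j}-P_H\|+(\tfrac34)^m\|D_1-P_H\|\Big).\]
If $S_m\approx P_H$, we get $D_m\approx P_H$. Multiplying on the left by $\pi(J)$ proves \eqref{eq:shrink}.

Theorem \ref{thm:lafforgue} and \eqref{eq:shrink} give $\pi(J)\pi(a^m)\pi(K)\approx P_H$. We apply this to the representation $g\mapsto\pi(g^{\mathsf T})^*$ and take adjoints, and obtain $\pi(K)\pi(a^m)\pi(J')\approx P_H$. A second use of \eqref{eq:shrink} yields
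\begin{equation}\label{eq:JJ}
\pi(J)\pi(a^m)\pi(J')\approx P_H.
\end{equation}

Now let $T_m=\pi(K_1)\pi(a^m)\pi(K_1)$, and put
\[X=x_{21}(\varpi\cO),\quad Y=x_{13}(\varpi^{1-3m}\cO),\quad C=x_{23}(\varpi^{2-3m}\cO),\quad z=x_{23}(1).\]
The compact group $XYC$ consists of short elements, and $[x_{21}(t),x_{13}(t')]=x_{23}(tt')$. If $\chi(z)\ne1$, then $X_\chi\subseteq x_{21}(\varpi^{3m}\cO)$. So Lemma \ref{lem:heis} applies with $n=2^{3m-1}$.

We have $K_1=N^-(\varpi\cO)(B\cap K_1)$, and conjugation by $a^{-m}$ maps both $B\cap K_1$ and $Y$ into $K_1$. Moreover $z$ normalises $N^-(\varpi\cO)$. Hence
\[(1-\pi(z))T_m=\pi(N^-(\varpi\cO))\,(1-\pi(z))\pi(X)\pi(Y)\,\pi(a^m)\pi(K_1)\approx0.\]
By symmetry the same holds for $x_{32}(1)$. These two elements generate a group $\Sigma\cong\SL_2(\F_2)$ that commutes with $T_m$, and we get $T_m\approx\pi(\Sigma)T_m=T_m\pi(\Sigma)$.

Finally, $T_m$ is invariant under $x_{12}(1)$ and $x_{13}(1)$ on the left, and under $x_{21}(1)$ and $x_{31}(1)$ on the right. So $\pi(\Sigma)T_m$ is left $J$-invariant and right $J'$-invariant. It therefore equals $\pi(J)\pi(a^m)\pi(J')$, and \eqref{eq:JJ} concludes the proof.
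\end{proof}

\section{Groups of locally constant maps}

For a subset $\ell$ of the Fano plane $\mathbb P^2(\F_2)$, let $Z_\ell\subseteq Z$ be its preimage under reduction modulo $\varpi$. Let $p=[0:1:0]\in\mathbb P^2(\F_2)$ and $W=Z_{\{p\}}$. We first show that $P_H$ can be approximated while keeping control of the translates of $W$.

\begin{lemma}\label{lem:cones}
Let $\ell$ be a line of the Fano plane and let $r\in\ell$. There are short random elements $g\in H$ such that $\E\pi(g)\approx P_H\approx\E\pi(g^{-1})$, and such that $Z_{\{r\}}\subseteq gW\subseteq Z_\ell$ always holds.
\end{lemma}

\begin{proof}
The group $K$ is transitive on the flags of the Fano plane. So, after multiplying $g$ on the left by an element of $K$, we may assume that $\ell=\{y_3=0\}$ and $r=p$. Take $g$ uniform in $K_1a^mK_1$. The first assertion is Proposition \ref{prop:mixing}.

We have $a^{-m}[y_1:y_2:y_3]=[\varpi^{3m}y_1:y_2:y_3]$. So a point of $Z$ whose reduction is not $[1:0:0]$ belongs to $a^mW$ if and only if its reduction lies on $\ell$. Since $[1:0:0]\in\ell$, this gives $W\subseteq a^mW\subseteq Z_\ell$. The second assertion follows, because $K_1$ preserves $W$ and $Z_\ell$.
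\end{proof}

For $q\in Q$ and a clopen set $U\subseteq Z$, let $q^U\in C(Z,Q)$ be equal to $q$ on $U$ and to $1$ elsewhere. Then $gq^Ug^{-1}=q^{gU}$ for $g\in H$, and $[q^U,q'^{\,U'}]=[q,q']^{U\cap U'}$. We now restate and prove Theorem \ref{thm:maps}.

\begin{theorem}\label{thm:L}
Let $Q$ be a finitely generated perfect group which is generated by Heisenberg involutions. Then $L=C(Z,Q)\rtimes H$ has strong property (T). Its Kazhdan projection $P_L$ is a limit of probability densities.
\end{theorem}

\begin{proof}
Let $z_1,\dots,z_d$ be Heisenberg involutions generating $Q$. Consider the clopen sets $U$ for which $Q^U$ lies in the subgroup generated by $H$ and $Q^W$. They include the seven residue classes, and they form a Boolean algebra because $Q$ is perfect. This algebra separates points, since $H$ is $2$-transitive on $Z$. So it contains all clopen sets. Hence $L$ is generated by $K$, $a$ and $z_1^W,\dots,z_d^W$.

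Put $T(q)=P_H\pi(q^W)P_H$. We claim that these operators commute. Apply Lemma \ref{lem:cones} to a line that does not contain $p$. Then $q^W$ commutes with $q'^{\,gW}$, so
\[P_H\pi(q^W)\pi(g)\pi(q'^{\,W})P_H=P_H\pi(q^Wq'^{\,gW})P_H=P_H\pi(q'^{\,W})\pi(g^{-1})\pi(q^W)P_H.\]
Averaging over $g$ and letting $m\to\infty$ gives $T(q)T(q')=T(q')T(q)$.

Let $z$ be one of the $z_i$, with associated homomorphisms $x$ and $y$. Put $X_m=x(I_m)$, $Y_m=y(I_m)$ and
\[R_m(z)=P_H\pi(X_m^W)P_H\pi(Y_m^W)P_H.\]
Let $g$ and $g'$ be independent random elements given by Lemma \ref{lem:cones}, for $r=p$ and two distinct lines through $p$. Then $gW\cap g'W=W$. Replacing the first factor $P_H$ by $\E\pi(g)$, and then the second by $\E\pi(g')$, we get
\[R_m(z)\approx\E_g\,\pi(X_m^{gW})P_H\pi(Y_m^W)P_H\approx\E_{g,g'}\,\pi(X_m^{gW})\pi(Y_m^{g'W})P_H.\]
We have $[x(i)^{gW},y(j)^{g'W}]=(z^W)^{i\cdot j}$. The finite group $X_m^{gW}Y_m^{g'W}\langle z^W\rangle$ consists of short elements, and $z^W$ is central in it. So Lemma \ref{lem:heis}, with $n=2^m$, shows that $\pi(z^W)R_m(z)\approx R_m(z)$.

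Let $R_m=R_m(z_1)\cdots R_m(z_d)$. By the claim, any of the factors can be written first. Hence $\pi(z_i^W)R_m\approx R_m$ for all $i$. Also $\pi(h)R_m=R_m$ for $h\in H$. Replacing each $P_H$ in $R_m$ by $\pi(K)\pi(a^m)\pi(K)$ gives probability densities that satisfy the assumptions of Lemma \ref{lem:criterion}.
\end{proof}

\section{A uniformly bounded representation}

In this section Hilbert spaces are real.

\subsection{Trees of Hilbert spaces}

We say that a representation $\rho$ on a Hilbert space is \emph{tame along} a closed subspace $\cA$ if
\[\|\rho(q)v\|^2\le\|v\|^2+28\dist(v,\cA)^2\qquad\text{for all $q$ and $v$}.\]
Such a representation is uniformly bounded by $\sqrt{29}<6$. We shall build examples by gluing Hilbert spaces along a tree. This is in the spirit of the uniformly bounded representations of free groups and free products in \cite{PS,Boz,Wys}.

Consider a tree whose vertices are alternately white and black. To each white vertex $w$ we attach a Hilbert space $\cA_w$, and to each black vertex $b$ a vector space $\cB_b$. To each edge $(w,b)$ we attach an embedding $\cA_w\subseteq\cB_b$, together with a Hilbert norm $\|\cdot\|_{w,b}$ on $\cB_b$ that extends the norm of $\cA_w$. We assume that for any two neighbours $w,w'$ of $b$,
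\begin{equation}\label{eq:edge}
\|v\|_{w',b}^2\le\|v\|_{w,b}^2+28\dist_{w,b}(v,\cA_w)^2\qquad(v\in\cB_b).
\end{equation}

Let $\mathcal V$ be the quotient of $\bigoplus_b\cB_b$ in which, for each $w$, the different copies of $\cA_w$ are identified. Fix a white vertex $w$. For a black vertex $b$, let $w(b)$ be its neighbour in the direction of $w$. Let $\cB_b^w$ be the orthogonal complement of $\cA_{w(b)}$ in $(\cB_b,\|\cdot\|_{w(b),b})$. Since the graph is a tree,
\[\mathcal V=\cA_w\oplus\bigoplus_b\cB_b^w.\]
Declaring this sum to be orthogonal defines a norm $\|\cdot\|_w$ on $\mathcal V$.

\begin{lemma}\label{lem:tree}
A group of automorphisms of these data acts on the completion of $(\mathcal V,\|\cdot\|_w)$, and this representation is tame along $\cA_w$.
\end{lemma}

\begin{proof}
Since $\|qv\|_w=\|v\|_{q^{-1}w}$, it is enough to compare $\|\cdot\|_w$ with $\|\cdot\|_{w'}$ for another white vertex $w'$. Let $w=w_0,b_1,w_1,\dots,b_n,w_n=w'$ be the path between them. Write $v=\xi_0+\eta_1+\dots+\eta_n+v'$, where $\xi_0\in\cA_w$, $\eta_i\in\cB_{b_i}^w$, and $v'$ is the sum of the components at the other black vertices. The summands at these other vertices, and their norms, are the same for $w$ and for $w'$.

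Define $\xi_i\in\cA_{w_i}$ and $\zeta_i\in\cB_{b_i}^{w'}$ recursively by $\xi_{i-1}+\eta_i=\xi_i+\zeta_i$. By \eqref{eq:edge},
\[\|\xi_i\|^2+\|\zeta_i\|^2\le\|\xi_{i-1}\|^2+29\|\eta_i\|^2.\]
We have $v=\xi_n+\zeta_1+\dots+\zeta_n+v'$. Summing over $i$ therefore gives
\[\|v\|_{w'}^2\le\|v\|_w^2+28\sum_i\|\eta_i\|^2.\qedhere\]
\end{proof}

From now on we fix
\[\lambda=\tfrac32,\qquad\kappa=\lambda^6,\qquad\text{so that }\kappa^2>128.\]

\begin{lemma}\label{lem:pattern}
There is a representation of a group, tame along the line spanned by a unit vector $u$, and there are group elements $q_{ij}$ for $i,j\in I$, such that the vectors $v_{ij}=\lambda^{i\cdot j}q_{ij}u$ satisfy
\[v_{ij}=v_{i0}+v_{0j}-v_{00}.\]
\end{lemma}

\begin{proof}
Let $\cB=\ell^2(I)\oplus\ell^2(I)$, with its usual norm $|\cdot|$. For $\alpha=(i,j)\in I^2$ put
\[u_\alpha=\lambda^{-i\cdot j}(\delta_i,\delta_j)/\sqrt2,\qquad\|tu_\alpha+\eta\|_\alpha^2=t^2+\tfrac12|\eta|^2\quad(t\in\mathbb R,\ \eta\perp u_\alpha).\]
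Take the graph with one white vertex, carrying $\mathbb R$, one black vertex, carrying $\cB$, and one edge for each $\alpha$. This edge carries the embedding $1\mapsto u_\alpha$ and the norm $\|\cdot\|_\alpha$. We lift these data to the universal cover and check \eqref{eq:edge}.

Let $\alpha\ne\beta$ and $v=tu_\alpha+\eta=t'u_\beta+\zeta$, with $\eta\perp u_\alpha$ and $\zeta\perp u_\beta$. Put $r=|tu_\alpha|$ and $r'=|t'u_\beta|$. Then $r\le|t|$ and $|t'|\le\lambda r'$. The cosine of the angle between $u_\alpha$ and $u_\beta$ is $0$ or $\frac12$, so $r'\le\frac r2+|\eta|$. Hence
\[\|v\|_\beta^2\le\tfrac94r'^2+\tfrac12(r^2+|\eta|^2-r'^2)\le\tfrac{15}{16}r^2+\tfrac74r|\eta|+\tfrac94|\eta|^2\le t^2+\tfrac{29}2|\eta|^2,\]
which is \eqref{eq:edge}.

Now apply Lemma \ref{lem:tree} to the deck group. Fix a black vertex of the cover, and let $w_\alpha$ be its neighbour along the edge $\alpha$. Take $w_{00}$ as the base vertex and $u=u_{00}$. The deck transformation $q_\alpha$ that sends $w_{00}$ to $w_\alpha$ satisfies $q_\alpha u=u_\alpha$. So $v_{ij}=(\delta_i,\delta_j)/\sqrt2$.
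\end{proof}

\subsection{The group \texorpdfstring{$Q$}{Q}}

\begin{proposition}\label{prop:Q}
There are a finitely generated perfect group $Q$, a representation of $Q$ on a Hilbert space $\cH$ by operators of norm at most $6$, and an orthonormal family $(e_k,e'_k,e''_k)_{k\in I}$ in $\cH$, with the following properties.
\begin{enumerate}
\item $Q$ is generated by finitely many Heisenberg involutions. Each of them fixes all the $e'_k$, or fixes all the $e''_k$.
\item Some $\iota\in Q$ sends $e_0$ to $-e_0$. For $k\in I_m$, the vectors $e_k,e'_k,e''_k$ are images of $e_0$ under short elements. For $l\in I_m$ there is a short $\tau_l$ with $\tau_le_k=e_{k+l}$ for all $k$.
\item For $l\in I_m$ there is a short $\sigma_l$ that exchanges $e_k$ and $e'_k$ when $k\cdot l=1$, and fixes both when $k\cdot l=0$. The same holds with $e''$ in place of $e'$.
\item For $i,j\in I_m$ there are short $q_{ij}$ such that the vectors $v_{ijk}=\lambda^{i\cdot j}q_{ij}e_k$ satisfy
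\[v_{ijk}=v_{i0k}+v_{0jk}-v_{00k}.\]
\item For $n\ge1$ there are $o_n,o'_n\in Q$ of length $O(n)$ such that
\[o_ne_k=e_k+\kappa^{-2n}o'_ne_0\qquad\text{for all }k\in I_{14n}.\]
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\cA_0$ be a Hilbert space with orthonormal basis $(e_k,e'_k)_{k\in I}$. Tensor the representation of Lemma \ref{lem:pattern} with the standard representation of the orthogonal group of $\cA_0$. This gives a representation of the direct product which is tame along $u\otimes\cA_0$. We identify this subspace with $\cA_0$. The operators $q_{ij}\otimes1$ satisfy the identity in (iv).

The orthogonal group of $\cA_0$ contains operators $\iota$, $\tau_l$ and $\sigma_l$ as in (ii) and (iii), and the operator exchanging $e_k$ and $e_k'$ for all $k$. For (v), put $\varepsilon=\kappa^{-2n}\le2^{-7n}$. Since $2^{14n}\varepsilon^2/4\le1$, there is a unit vector $v\in\cA_0$ with $\langle v,e_k\rangle=-\varepsilon/2$ for all $k\in I_{14n}$. The family $(e_k+\varepsilon v)_{k\in I_{14n}}$ is then orthonormal. So there are orthogonal operators with $o'_ne_0=v$ and $o_ne_k=e_k+\varepsilon v$ for these $k$.

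Next we make these operators short. Only $2^{O(m)}$ of them have their indices in $I_m$ or in $\{1,\dots,m\}$. So we can list them all as $A_1,A_2,\dots$ in such a way that those are among the first $2^{O(m)}$. In the free group $F_3=\langle b_1,b_2,b_3\rangle$, list the elements $w_1,w_2,\dots$ of $\langle b_1,b_2\rangle$ by increasing length. The elements $w_nb_3w_n^{-1}$ have length $O(\log(n+1))$ and freely generate a subgroup $\Phi$. We let $w_nb_3w_n^{-1}$ act by $A_n$.

Let $\Lambda$ be the Heisenberg group of the standard bilinear form on $\bigoplus_\Z\F_2$, extended by the shift. It is finitely generated, and its central involution is a Heisenberg involution. Every countable group embeds in a finitely generated simple group \cite{Hall}. Let $Q_1$ be a finitely generated simple group containing $F_3\times\Lambda$. It is generated by finitely many conjugates of that involution, and these are again Heisenberg involutions.

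Induce the representation from $\Phi$ to $Q_1$. The new space is an $\ell^2$-sum of copies of the old one, indexed by $Q_1/\Phi$. An element of $Q_1$ permutes the copies and applies an element of $\Phi$ to each of them. So this representation is tame along the subspace $\cA_0$ of the base copy. Add a trivial summand with orthonormal basis $(e''_k)_{k\in I}$. We obtain a representation of $Q_1$ on a space $\cB_1$, tame along the closed span $\cA$ of the $e_k,e_k',e_k''$. Let $(Q_2,\cB_2)$ be a second copy of $(Q_1,\cB_1)$, in which the names $e'_k$ and $e''_k$ are exchanged.

Finally, let $Q=Q_1*Q_2$. It is perfect. It acts on the subdivided Bass--Serre tree, whose white vertices are the elements $q\in Q$ and whose black vertices are the cosets $qQ_i$. Attach a copy of $\cA$ to each $q$, and the space $qQ_i\times_{Q_i}\cB_i$ to $qQ_i$. The edge $(q,qQ_i)$ carries the embedding $v\mapsto[q,v]$ and the norm $\|[q,v]\|=\|v\|$. Condition \eqref{eq:edge} is the tameness of $\cB_i$.

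Lemma \ref{lem:tree}, with base vertex $1$, now gives a representation of $Q$ with norms at most $\sqrt{29}$. It contains $\cB_i$ as a $Q_i$-subrepresentation for $i=1,2$, and the two copies of $\cA$ are identified. Properties (i)--(v) follow.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}

\subsection{The group and its lattice}

Let $Q$ and $\cH$ be as in Proposition \ref{prop:Q}, and let $L=C(Z,Q)\rtimes H$. Let $V\subseteq\cH$ be the $\Z[\frac16]$-span of the orbit $Qe_0$. We denote by $\val$ the valuation of $F$, and put $\val(y)=\min_i\val(y_i)$ for $y\in F^3$.

A function $f$ on $F^3\setminus\{0\}$ is called \emph{homogeneous} if it is locally constant and
\[f(ty)=\kappa^{\val(t)}f(y)\qquad(t\in F^\times).\]
Let $M$ be the additive group of homogeneous functions with values in $V$. Let $\Theta$ be the set of homogeneous functions with values in $\lambda^\Z$. It contains the $K$-invariant function $\theta_0(y)=\kappa^{\val(y)}$, and $M=\theta_0\,C(Z,V)$.

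The group $C(Z,Q)$ acts on $M$ pointwise, and $H$ acts on $M$ and on $\Theta$ by $(gf)(y)=f(g^{-1}y)$. We define
\[N=M\rtimes C(Z,Q),\qquad G=N\rtimes H=M\rtimes L.\]
The group $N$ is countable, and each of its elements has an open stabiliser in $H$. So $G$ is a second countable locally compact group, in which $N$ is discrete and $H$ is open. Put
\[U_0=\{[1:y_2:y_3]\mid y_2,y_3\in\cO\},\qquad f_0=\theta_0e_01_{U_0}\in M.\]

\begin{lemma}\label{lem:gen}
The group $G$ is generated by $L$ and $f_0$. In particular it is compactly generated.
\end{lemma}

\begin{proof}
Let $M_0$ be the $L$-submodule generated by $f_0$. Let $n\in\Z$, and let $y\in F^3$ with $\val(y)=0$. Choose $g\in H$ with $g^{-1}y=(\varpi^n,0,0)$. Then $gf_0=\kappa^n\theta_0e_0$ over a neighbourhood of $[y]$. For every clopen subset $U$ of this neighbourhood,
\[(1-\iota^U)gf_0=2\kappa^n\theta_0e_01_U.\]
By compactness, $M_0$ contains $2\kappa^n\theta_0e_01_U$ for every clopen $U\subseteq Z$. The numbers $2\kappa^n$ generate the additive group $\Z[\frac16]$. Applying the elements of $Q^Z$, we conclude that $M_0=M$.
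\end{proof}

The subgroup $\Gamma=N\rtimes\SL_3(\F_2[\varpi^{-1}])$ is discrete, and $G/\Gamma=H/\SL_3(\F_2[\varpi^{-1}])$. So $\Gamma$ is a lattice. Theorem \ref{thm:G} below implies that $G$ has property (T), hence that $\Gamma$ is finitely generated.

\begin{proposition}\label{prop:lattice}
The group $\Gamma$ acts on a Hilbert space by $6$-Lipschitz affine maps without a fixed point. It does not have strong property (T).
\end{proposition}

\begin{proof}
Let $D=\F_2[\varpi^{-1}]^3\setminus\{0\}$ and $\mathcal K=\ell^2(D;\cH)$. The group $\SL_3(\F_2[\varpi^{-1}])$ permutes $D$, and $\varphi\in C(Z,Q)$ acts on the coordinate $y$ by $\varphi([y])$. Together they define a linear action with norms at most $6$.

For $d\ge0$, at most $8^{d+1}$ points of $D$ have valuation $-d$. At these points a given $f\in M$ has norm $O(\kappa^{-d})$. Since $\kappa^2>8$, restriction to $D$ defines an equivariant homomorphism $M\to\mathcal K$. We let $M$ act by the corresponding translations. This defines an affine action of $\Gamma$. It has no fixed point, because $f_0(1,0,0)\neq0$.

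Write this action as $\gamma\cdot\xi=\rho(\gamma)\xi+b(\gamma)$. The linear representation $(\xi,t)\mapsto(\rho(\gamma)\xi+tb(\gamma),t)$ on the complexification of $\mathcal K\oplus\mathbb R$ has norms $O(1+|\gamma|)$. So for every $s>0$ it is an $(s,c)$-representation for some $c$. A Kazhdan projection acts as the identity on the trivial quotient given by the coordinate $t$. It would therefore send $(0,1)$ to an invariant vector $(\xi,1)$, and the real part of $\xi$ would be a fixed point.
\end{proof}

The last paragraph applies to any group with strong property (T). It shows that all continuous uniformly Lipschitz affine actions of such a group on Hilbert spaces have fixed points.

\subsection{Averages along orthonormal families}

From now on, $\pi$ runs over the $(s,c)$-representations of $G$, and $P_L$ is the projection given by Theorem \ref{thm:L}. For $h\in L$ and $f\in M$ we have
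\[\pi(h)\pi(f)P_L=\pi(h\cdot f)P_L,\]
where $h\cdot f\in M$ denotes the action. For $\theta\in\Theta$, put
\[A_m(\theta)=\E_{k\in I_m}\pi(\theta e_k)P_L.\]

In the next two lemmas we fix $\theta\in\Theta$ and a clopen set $U\subseteq Z$. If $q\in Q$ is short, then $q^U$ is short in $G$. So is $\theta\,(qe_0)1_U$, which is the conjugate by $q^U$ of a fixed element. The implied constants depend on $\theta$ and $U$. This is harmless, because only finitely many pairs $(\theta,U)$ will be used. In the rest of this section, \emph{every relation $\approx$ holds at rate $\frac12\log2$}.

\begin{lemma}\label{lem:limit}
There is an operator $A(\theta)$ with $A_m(\theta)\approx A(\theta)$. It satisfies $\pi(q^U)A(\theta)=A(\theta)$ for all $q\in Q$.
\end{lemma}

\begin{proof}
For $k\in I_m$, put
\[\varphi_k=\theta e'_k1_U+\theta e_k1_{Z\setminus U},\qquad D_k=(\pi(\theta e_k)-\pi(\varphi_k))P_L.\]
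By Proposition \ref{prop:Q}(iii), we have $\pi(\sigma_l^U)D_k=(-1)^{k\cdot l}D_k$. Hence, by Lemma \ref{lem:walsh},
\[\E_kD_k=\E_{l\in I_m}\pi(\sigma_l^U)^{-1}\,\E_k(-1)^{k\cdot l}D_k\approx0.\]
So $A_m(\theta)\approx\E_k\pi(\varphi_k)P_L$. The right-hand side is invariant under $q^U$ whenever $q$ fixes all the $e'_k$. The same argument applies to the $e''_k$. By Proposition \ref{prop:Q}(i), we obtain
\begin{equation}\label{eq:qinv}
\pi(q^U)A_m(\theta)\approx A_m(\theta)
\end{equation}
for the generators of $Q$, and hence for all short $q$.

For $l\in I_{m+1}\setminus I_m$ we have $A_{m+1}(\theta)=\frac12(1+\pi(\tau_l^Z))A_m(\theta)$. So \eqref{eq:qinv}, with $Z$ in place of $U$, gives $A_{m+1}(\theta)\approx A_m(\theta)$. Both assertions follow.
\end{proof}

The next lemma is where the non-orthogonal operators $q_{ij}$ are used.

\begin{lemma}\label{lem:scale}
Let $\theta'$ be equal to $\lambda\theta$ over $U$ and to $\theta$ elsewhere. Then $A(\theta')=A(\theta)$.
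\end{lemma}

\begin{proof}
For $i,j\in I_m$, put
\[B_{ij}=\E_{k\in I_m}\pi\big(\theta v_{ijk}1_U+\theta e_k1_{Z\setminus U}\big)P_L.\]
If $i\cdot j=0$, then $B_{ij}=\pi(q_{ij}^U)A_m(\theta)\approx A(\theta)$, by Lemma \ref{lem:limit}. If $i\cdot j=1$, then $B_{ij}=\pi(q_{ij}^U)A_m(\theta')\approx A(\theta')$. Each case occurs for a proportion of the pairs that tends to $\frac12$. Therefore
\[\E_{i,j}(-1)^{i\cdot j}B_{ij}\longrightarrow\tfrac12\big(A(\theta)-A(\theta')\big).\]
On the other hand, Proposition \ref{prop:Q}(iv) gives $B_{ij}=\E_k\pi(\varphi_{ik})\pi(\psi_{jk})P_L$, where
\[\varphi_{ik}=\theta v_{i0k}1_U+\theta e_k1_{Z\setminus U},\qquad\psi_{jk}=\theta(v_{0jk}-v_{00k})1_U.\]
These elements are short. So, by Lemma \ref{lem:walsh},
\[\E_{i,j}(-1)^{i\cdot j}B_{ij}=\E_k\E_i\,\pi(\varphi_{ik})\,\E_j(-1)^{i\cdot j}\pi(\psi_{jk})P_L\approx0.\qedhere\]
\end{proof}

\begin{corollary}\label{cor:Linv}
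For $s$ small enough, the operator $P=A(\theta_0)$ satisfies $\pi(h)P=P$ for all $h\in L$.
\end{corollary}

\begin{proof}
For $g\in H$ we have $\pi(g)A_m(\theta_0)=A_m(g\theta_0)$. So $P$ is $K$-invariant. The ratio $(a\theta_0)/\theta_0$ is a locally constant map $Z\to\lambda^\Z$, so finitely many applications of Lemma \ref{lem:scale} give $\pi(a)P=A(a\theta_0)=P$. By Lemma \ref{lem:limit}, $P$ is also $Q^W$-invariant. Finally, $K$, $a$ and $Q^W$ generate $L$.
\end{proof}

\subsection{Invariance under translations}

We can now prove the first part of Theorem \ref{thm:main}.

\begin{theorem}\label{thm:G}
The group $G$ has strong property (T).
\end{theorem}

\begin{proof}
The subgroup $L$ is open in $G$, so $P$ is a limit of probability densities in $\mathcal C_{s,c}(G)$. By Corollary \ref{cor:Linv} and Lemma \ref{lem:gen}, it remains to show that $\pi(f_0)P=P$.

We start with small multiples of $f_0$. Let $n\geq1$ and $m=14n$, and put
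\[f'=\kappa^{-2n}\,(o'_n)^{U_0}\cdot f_0=o_n^{U_0}\cdot f_0-f_0.\]
The two expressions agree by Proposition \ref{prop:Q}(v), and the second shows that $f'$ is short. By the same property,
\[P=\pi(o_n^{U_0})P\approx\pi(o_n^{U_0})A_m(\theta_0)=\pi(f')A_m(\theta_0)\approx\pi(f')P.\]
Multiplying on the left by the inverse of $\pi((o'_n)^{U_0})$ gives $\pi(\kappa^{-2n}f_0)P\approx P$. Note that $2^{-m/2}=128^{-n}$. So, for $s$ small enough and every $c$, there is a constant $C$ such that
\begin{equation}\label{eq:small}
\|(\pi(\kappa^{-2n}f_0)-1)P\|\le C\,100^{-n}\qquad(n\geq1).
\end{equation}

Next we cut $f_0$ into $64^n$ pieces. Choose a set $\Omega\subseteq\cO^2$ of $64$ representatives modulo $\varpi^3$. For $t=(t_2,t_3)\in\Omega$, put $g_t=x_{21}(t_2)x_{31}(t_3)a$. Then
\[g_t(1,y_2,y_3)=\varpi^{-2}(1,\,t_2+\varpi^3y_2,\,t_3+\varpi^3y_3).\]
So the sets $g_tU_0$ partition $U_0$, and $g_t\theta_0=\kappa^2\theta_0$ over $g_tU_0$. For a word $w\in\Omega^n$, let $g_w$ be the corresponding product of the $g_t$. By induction, the sets $g_wU_0$ partition $U_0$, and
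\[g_w\cdot(\kappa^{-2n}f_0)=\theta_0e_01_{g_wU_0}.\]
Order $\Omega$, and order $\Omega^n$ lexicographically. Put
\[U_{<w}=\bigcup_{w'<w}g_{w'}U_0,\qquad f_{<w}=\theta_0e_01_{U_{<w}}.\]
By telescoping, and because $\pi(g_w^{-1})P=P$, we have
\begin{equation}\label{eq:telescope}
(\pi(f_0)-1)P=\sum_{w\in\Omega^n}\pi(f_{<w})\pi(g_w)\,\big(\pi(\kappa^{-2n}f_0)-1\big)P.
\end{equation}

The elements $g_w$ have length $O(n)$, and we claim that so do the $f_{<w}$. For $t\in\Omega$, the set $U_{<tw}$ is the disjoint union of $U_{<t}$ and $g_tU_{<w}$. Hence
\[\iota^{U_{<tw}}=\iota^{U_{<t}}\,g_t\,\iota^{U_{<w}}g_t^{-1},\]
and by induction $\iota^{U_{<w}}$ has length $O(n)$. Now $f_{<w}=(1-\iota^{U_{<w}})\cdot(\frac12\theta_0e_0)$ is the commutator of $\iota^{U_{<w}}$ with a fixed element of $M$. This proves the claim.

By \eqref{eq:small} and \eqref{eq:telescope}, there is a constant $D$, depending only on $G$ and its generating set, such that
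\[\|(\pi(f_0)-1)P\|\le Ce^{c}\,e^{Dsn}\Big(\frac{64}{100}\Big)^n\qquad(n\geq1).\]
Take $s$ so small that $e^{Ds}<100/64$, and let $n\to\infty$. We get $\pi(f_0)P=P$. So $P$ is a Kazhdan projection in $\mathcal C_{s,c}(G)$, for every $c$.
\end{proof}

\section{Further remarks and questions}

\noindent\textbf{Integrability.}
If $\Gamma$ were square-integrable in $G$, the action of Proposition \ref{prop:lattice} could be induced as in \cite[\S8]{BFGM}. This would give a uniformly Lipschitz affine action of $G$ on a Hilbert space without a fixed point, contradicting Theorem \ref{thm:G}. So $\Gamma$ is a lattice in a Kazhdan group which is not square-integrable. The positive result of \cite{dlS1} on undistorted lattices assumes a formally stronger property of the ambient group, so the following case is still open.

\begin{que}
Does strong property (T) pass to undistorted lattices?
\end{que}

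\noindent\textbf{Banach spaces.}
The last step of the proof compares the exponent $\frac12$ of Lemma \ref{lem:walsh} with the decay parameter $\kappa$. In Banach spaces of non-trivial type the corresponding exponent is positive, but it depends on the space. Our argument therefore does not treat all these spaces with a single group.

\begin{que}
Suppose that a locally compact group has strong property (T) with respect to every class of Banach spaces of non-trivial type. Must its lattices have strong property (T)?
\end{que}

\end{document}
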